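# The classification of parallel submanifolds of symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify submanifolds with parallel second fundamental form in Riemannian symmetric spaces of arbitrary rank, up to totally geodesic immersions. Each is a product of extrinsically symmetric submanifolds, circles, and exceptional surfaces. The exceptional surfaces are one sphere immersed in $G_2/SO(4)$ and a family of flat surfaces in products of complex projective planes. In arbitrary signature we prove that a parallel submanifold is extrinsically symmetric in a totally geodesic submanifold under two hypotheses, neither of which can be dropped.

## 1. Introduction

An isometric immersion $f:M\to N$ is *parallel* if its second fundamental form $\alpha$ is parallel. For $q\in M$, let $\sigma_q$ be $-1$ on $T_qM$ and $+1$ on the normal space. The immersion is *symmetric* if each $\sigma_q$ is the differential of an isometry $s_q$ of $N$ with $s_qf(\exp_qx)=f(\exp_q(-x))$. We say that $f$ is *symmetric in a totally geodesic submanifold* if it is a symmetric immersion followed by a totally geodesic one. Such immersions are parallel.

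In a flat ambient space, complete parallel submanifolds are symmetric. Ferus [F] classified them in Euclidean space. Kath [Ka] described them algebraically in every signature, starting from the fact that they lie in their, possibly degenerate, osculating space. This paper treats the same classification problem for curved symmetric ambient spaces, where parallel no longer implies symmetric.

### Previous results

The *symmetric* submanifolds of Riemannian symmetric spaces were classified by Ferus, Naitoh and others, with the last step due to Berndt, Eschenburg, Naitoh and Tsukada [F, N, BENT]; see [BCO, Ch. 9]. As far as I know, *parallel* submanifolds had been classified only in the following ambient spaces:

* space forms and symmetric spaces of rank one (Ferus, Backes–Reckziegel, Takeuchi, Naitoh, Tsukada and others; see [BCO, Ch. 9]);
* products of two space forms (Mendonça–Tojeiro [MT]);
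* the Grassmannian of oriented real 2-planes and its noncompact dual (Jentsch [J4]).

There are also results for Kähler submanifolds [T, ADM]. For ambient spaces of compact or noncompact type, Jentsch [J2, J3] proved extrinsic homogeneity when every irreducible factor of $M$ has dimension at least three and is not mapped into a flat.

In rank one and in the 2-Grassmannian, every complete parallel submanifold other than a curve is symmetric in a totally geodesic submanifold. Jentsch [J4, §1] asked whether some analogue holds in the other spaces of rank two. We answer this in every rank.

### Results

Two kinds of surfaces must be added to the known examples.

**(G)** Let $\mathfrak g$ be the compact Lie algebra of type $G_2$. Choose Chevalley generators $E_i,F_i,h_i$ of $\mathfrak g_{\mathbb C}$ with $\bar E_i=-F_i$, where $E_1$ belongs to the short simple root. The involution that is $-1$ on $E_1,F_1$ and $+1$ on $E_2,F_2$ defines $G_2/SO(4)$. The element $\sqrt6E_1+\sqrt{10}E_2$ and its conjugate generate the complexification of a principal $\mathfrak{su}(2)$. The orbit of the corresponding subgroup through the base point gives an immersion
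$$S^2\to G_2/SO(4).$$
The ambient metric may have any scale.

**(F)** Let $\zeta=e^{2\pi i/3}$, and let
$$\varphi:\mathbb C\to\mathbb CP^2,\qquad \varphi(w)=\big[e^{i\sqrt2\operatorname{Re}w}:e^{i\sqrt2\operatorname{Re}(\zeta w)}:e^{i\sqrt2\operatorname{Re}(\zeta^2w)}\big]$$
be the Clifford torus. Take $k\ge2$ and unit complex numbers $\lambda_1,\dots,\lambda_k$ with distinct sixth powers. Give $(\mathbb CP^2)^k$ any product metric $\sum r_j^2g_{FS}$, and put
$$\Phi:\mathbb C\to(\mathbb CP^2)^k,\qquad \Phi(w)=(\varphi(\lambda_1w),\dots,\varphi(\lambda_kw)).$$

A *circle* is a parallel curve that is not a geodesic. Every unit vector, together with a nonzero acceleration orthogonal to it, determines exactly one circle.

**Theorem A.** *Let $f:M\to N$ be a parallel isometric immersion of a complete simply connected manifold into a Riemannian symmetric space. Then there are simply connected symmetric spaces $N_0,\dots,N_r$, a totally geodesic isometric immersion $\iota:N_0\times\dots\times N_r\to N$, and a Riemannian splitting $M=N_0\times M_1\times\dots\times M_r$ such that*
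$$f=\iota\circ(\mathrm{id}\times f_1\times\dots\times f_r).$$
*Each $f_i:M_i\to N_i$ is congruent to one of the following:*

* **(S)** *a symmetric immersion of dimension at least two into a Euclidean space or an irreducible symmetric space, whose normal spaces are spanned by the values of $\alpha$;*
* **(C)** *a circle;*
* *the sphere* **(G)**;
* *a flat surface* **(F)**.

*Conversely, every such map is parallel. The surfaces* (G) *and* (F) *are not symmetric in any totally geodesic submanifold.*

The global assumptions lose nothing, since every parallel submanifold extends to a complete immersed one [JR, Thm. 7]. Totally geodesic submanifolds are parallel, so $\iota$ has to appear in the statement. We do not classify the possible $\iota$.

The factors (S) are known [BCO, Ch. 9; BENT]. They are:

* symmetric submanifolds of real space forms;
* complex or Lagrangian symmetric submanifolds of complex space forms;
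* totally complex symmetric submanifolds of half dimension in quaternionic space forms;
* members of the families associated with irreducible symmetric R-spaces.

Our proof does not use this list.

**Corollary.** *In the situation of Theorem A:*

1. *If $M$ has no Euclidean factor and no 2-sphere factor, then $f$ is symmetric in a totally geodesic submanifold.*
2. *If $M$ is irreducible of dimension at least two, the same holds unless $f$ is* (G) *followed by a totally geodesic immersion.*
3. *If $N$ has nonpositive curvature, only factors* (S) *and* (C) *occur.*

The main step works in every signature. Fix $p\in M$ and put
$$W=T_pM,\qquad Z=\operatorname{span}\alpha(W,W),\qquad O=W\oplus Z.$$
The first normal space $Z$ and the osculating space $O$ may be degenerate. Write $A_\xi$ for the shape operators.

**Theorem B.** *Let $f:M\to N$ be a parallel isometric immersion of a pseudo-Riemannian manifold into a pseudo-Riemannian symmetric space. Assume:*

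* (a) *the operators $A_\xi$, $\xi\in Z$, have no common kernel;*
* (b) *the restricted holonomy group of $M$ leaves no line in $W_{\mathbb C}$ invariant.*

*Then $O$ is tangent to a totally geodesic submanifold $\bar N$, possibly degenerate. Locally, $f$ takes values in $\bar N$ and is symmetric there, with affine metric-preserving symmetries.*

The sphere (G) shows that (b) cannot be dropped. Section 7 shows that (a) cannot be dropped, even when $M$ is a round sphere.

The proof rests on two ideas. The first Bianchi identity forces the osculating space to be curvature invariant, except along factors of dimension one or two. In the two-dimensional case, the second fundamental form produces Chevalley generators of type $A_2$, $B_2$, $G_2$ or $A_2^{(2)}$. The last two types give (G) and (F).

## 2. Preliminaries

Manifolds are connected, and tensors are extended complex multilinearly. In Sections 2 and 3 the signature is arbitrary.

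Let $f$ be parallel, let $o=f(p)$ and $\sigma=\sigma_p$, and let $R$ be the curvature tensor of $N$. On $f^*TN$ the ambient connection is $\nabla=D+H$, where $D=\nabla^M\oplus\nabla^\perp$ and
$$H_x(y+\xi)=\alpha(x,y)-A_\xi x .$$
Each $H_x$ is skew, preserves $O$, and anticommutes with $\sigma$. Since $DH=0$, the osculating spaces form a subbundle parallel for both connections. For tangent vectors we have
$$R(x,y)=R^D(x,y)+[H_x,H_y],\tag{1}$$
$$R^D(x,y)\alpha(z,w)=\alpha(R^M(x,y)z,w)+\alpha(z,R^M(x,y)w).\tag{2}$$

Let $\mathcal A\subset\operatorname{End}(O)$ be the associative algebra generated by $\sigma$ and the $H_x$. "Module" will mean a module over $\mathcal A$ or its complexification.

The next two lemmas are known in the Riemannian case. The first goes back to Strübing [S] and Dombrowski [D], and the second is due to Jentsch [J1, J4]. We give proofs valid in every signature.

**Lemma 1.**

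1. *The map $f\circ\exp_p$ is determined by the 2-jet $(W,\alpha_p)$.*
2. *If $O$ lies in a curvature-invariant subspace $L$, then $f\circ\exp_p$ takes values in the totally geodesic submanifold tangent to $L$.*
3. *An affine map $s$ of that submanifold which fixes $o$ and has differential $\sigma$ satisfies $sf(\exp_px)=f(\exp_p(-x))$.*

*Proof.* Along the geodesic $\exp_p(tx)$, in a $D$-parallel frame, $\nabla$ is $d/dt+H_x$ with $H_x$ constant. Hence the development of $t\mapsto f(\exp_ptx)$ in $T_oN$ is
$$c_x(t)=\int_0^te^{uH_x}x\,du\in O.\tag{3}$$
A curve is determined by its development, and $\sigma c_x=c_{-x}$. All three statements follow. ∎

Let $H_x$ act on tensors as a derivation. Let $U\subset\Lambda^2O$ be the smallest subspace that contains $\Lambda^2W$ and is invariant under all $H_x$.

**Lemma 2.** *For $b\in U$, the operator $R(b)$ preserves $O$. On $O$ we have*
$$R(H_xb)=[H_x,R(b)],\qquad R(\sigma b)=\sigma R(b)\sigma .$$

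*Proof.* By (1), $R(W,W)W\subset W$. So $\langle R(\cdot,\cdot)\cdot,\cdot\rangle$ vanishes on three tangent vectors and one normal vector. Together with $\nabla R=0$, this shows that the restriction of $R$ to $TM$ is $D$-parallel. By (1) and (2), the tensors $R^M$ and $\rho(y,z):=R(y,z)|_O$ are $D$-parallel too.

Put
$$b_k=H_{x_k}\cdots H_{x_1}(y\wedge z),\qquad \rho_k=\operatorname{ad}H_{x_k}\cdots\operatorname{ad}H_{x_1}\,\rho(y,z).$$
We claim that $R(b_k)v=\rho_kv$ for $v\in O$, at every point of $M$. This holds for $k=0$. Given it for $k$, extend all arguments $D$-parallel along a curve with initial velocity $x$ and apply $\nabla$. We get
$$R(H_xb_k)v+R(b_k)H_xv=H_x\rho_kv,$$
which is the claim for $k+1$. The $b_k$ span $U$, and $\sigma$ acts on both $b_k$ and $\rho_k$ by $(-1)^k$. ∎

If $f$ is symmetric in a totally geodesic submanifold, then $\sigma$ preserves the curvature tensor of that submanifold. This gives the necessary condition
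$$R(Z,W)Z\subset W.\tag{4}$$

We construct examples with the following criterion.

**Lemma 3.** *Let $G/K$ be a symmetric space with decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, its canonical connection, and an invariant, possibly degenerate, metric. Let $W\subset\mathfrak p$ be nondegenerate and let $\psi:W\to\mathfrak k$ be linear. Suppose a subalgebra $\mathfrak s$ has the form*
$$\mathfrak s=(\mathfrak s\cap\mathfrak k)\oplus\{x+\psi(x):x\in W\}.$$
*If $Z:=[\psi(W),W]$ is orthogonal to $W$ and $[\psi(W),Z]\subset W$, then the orbit of $\mathfrak s$ through the base point is parallel, and $\alpha(x,y)=[\psi(x),y]$.*

*Proof.* Put $X=x+\psi(x)$. For $v\in\mathfrak p$, the field $v(t)=\exp(tX)_*v$ has covariant derivative $[\psi(x),v]$ at $t=0$. For $v\in W$ this derivative is normal. This gives the formula for $\alpha$ and shows $Dv/dt=0$ at $t=0$. For $v=\alpha(y,z)$ we have $v(t)=\alpha(y(t),z(t))$, and the derivative is tangent. So $D\alpha=0$ at the base point, and hence everywhere. ∎

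## 3. The Bianchi argument

Let $\ker\alpha=\{x\in W:\alpha(x,W)=0\}$. Call a line in $W_{\mathbb C}$ *exceptional* if it is orthogonal to $\ker\alpha$ and invariant under all products $H_xH_y$. The existence of such a line does not depend on $p$, because $DH=0$.

**Proposition 4.** *Suppose there is no exceptional line. Then $O$ is curvature invariant, $\sigma$ is an automorphism of $R|_O$, and each $H_x$ is a derivation of $R|_O$.*

Let $\Omega\subset\Lambda^2O_{\mathbb C}^*$ be the annihilator of $U$.

**Lemma 5.** *Every $\omega\in\Omega$ satisfies $\sigma^*\omega=-\omega$ and $H_x\omega=0$.*

*Proof.* We have $\omega(W,W)=0$. For $y,z\in W$,
$$H_zH_y(y\wedge z)\equiv\alpha(y,y)\wedge\alpha(z,z)+\alpha(z,y)\wedge\alpha(y,z)\pmod{\Lambda^2W}.$$
The last term is zero, and the vectors $\alpha(y,y)$ span $Z$. So $\omega(Z,Z)=0$, and every element of $\Omega$ is odd under $\sigma$. The form $H_x\omega$ lies in $\Omega$ and is even, so it vanishes. ∎

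Let $\mathcal T$ be the space of trilinear forms $t$ on $O_{\mathbb C}$ such that
$$t(\cdot,\cdot,w)\in\Omega\quad\text{for all }w,\qquad t(u,v,w)+t(v,w,u)+t(w,u,v)=0 .$$

**Lemma 6.** *If $\mathcal T\ne0$, there is an exceptional line.*

*Proof.* For $a\in\mathcal A$ put $t^a(u,v,w)=t(u,v,aw)$. By Lemma 5,
$$t^\sigma(u,v,w)=-t(\sigma u,\sigma v,\sigma w),$$
$$t^{H_x}(u,v,w)=t(H_xu,v,w)+t(u,H_xv,w)+t(u,v,H_xw).$$
Both satisfy the cyclic identity, so $\mathcal T$ is a right module.

Choose a simple submodule of $\mathcal T$, and let $Q$ be its dual, a simple left module. Evaluation gives a nonzero trilinear map $\tau:O_{\mathbb C}^3\to Q$. It satisfies the cyclic identity, and each $\tau(u,v,\cdot)$ is a module homomorphism.

Fix a nonzero homomorphism $\pi=\tau(u_0,v_0,\cdot)$. It is surjective. The eigenspaces of $\sigma$ on $Q$ are
$$Q_-=\pi(W_{\mathbb C}),\qquad Q_+=\pi(Z_{\mathbb C})=\sum_xH_xQ_- .$$
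In particular $Q_-\neq0$. We claim that $\dim Q_-=1$. If $Q_+=0$, then every $H_x$ acts as zero, and the claim follows from simplicity. Assume now that $Q_+\ne0$.

First we show that every homomorphism $\pi':O_{\mathbb C}\to Q$ is a multiple of $\pi$. If not, $(\pi,\pi')$ maps onto $Q\oplus Q$ by Schur's lemma, and so maps $W_{\mathbb C}$ onto $Q_-\oplus Q_-$. Put $W_1=W_{\mathbb C}\cap\ker\pi'$ and $W_2=W_{\mathbb C}\cap\ker\pi$. Then
$$W_{\mathbb C}=W_1+W_2,\qquad \pi(W_1)=\pi'(W_2)=Q_-.$$
For $x\in W_1$ and $y\in W_2$, the symmetry $H_xy=H_yx$ gives
$$H_x\pi'(y)=H_y\pi'(x)=0,\qquad H_y\pi(x)=H_x\pi(y)=0.$$
Thus every $H_x$ kills $Q_-$, which contradicts $Q_+\ne0$.

It follows that $\tau(u,v,w)=\omega(u,v)\pi(w)$ for a nonzero 2-form $\omega$. The cyclic identity now says
$$\omega\wedge(\lambda\circ\pi)=0\qquad\text{for all }\lambda\in Q^*.$$
A nonzero 2-form is divisible by at most two linearly independent 1-forms. Hence $\dim Q\le2$, and the claim follows.

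So $W_{\mathbb C}\cap\ker\pi$ is a hyperplane $e^\perp$ invariant under all $H_xH_y$. The adjoint of $H_xH_y$ on $W$ is $H_yH_x$, so the line $\mathbb Ce$ is invariant too.

Finally let $w\in\ker\alpha$. For $\omega\in\Omega$ we have $\omega(w,W)=0$ and $\omega(w,H_xy)=-\omega(H_xw,y)=0$. So $\omega(w,\cdot)=0$, and the cyclic identity gives $\pi(w)=0$. Thus $e\perp\ker\alpha$. ∎

*Proof of Proposition 4.* By Lemma 6, $\mathcal T=0$. Let $\lambda$ be a linear form on $T_oN$ that vanishes on $O$. By Lemma 2 and the first Bianchi identity, the form $\lambda(R(u,v)w)$ on $O^3$ lies in $\mathcal T$. It is therefore zero, and $O$ is curvature invariant.

The tensors $\sigma^*R-R$ and $H_xR$ on $O$ also satisfy the Bianchi identity, and they vanish on $U\otimes O$ by Lemma 2. Their components lie in $\mathcal T$, so both tensors are zero. ∎

*Proof of Theorem B.* Suppose $\mathbb Ce$ is exceptional. The self-adjoint operator $A_{\alpha(x,e)}$ has image in $\mathbb Ce$. Hence, for some linear form $\beta$,
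$$A_{\alpha(x,e)}y=\beta(x)\langle e,y\rangle e=-H_yH_xe.\tag{5}$$
If $\beta=0$, then $\alpha(W,e)\perp Z$. This means that $A_\xi e=0$ for all $\xi\in Z$, contrary to (a). So the system of eigenvalues $-\beta(x)\langle e,y\rangle$ is nonzero, and it determines the line.

Joint eigenvectors with different systems of eigenvalues are linearly independent. Hence there are only finitely many exceptional lines. The restricted holonomy group is connected and permutes them, so it fixes each of them. This contradicts (b).

Proposition 4 therefore applies at every point. The space $O$ is tangent to a totally geodesic submanifold $\bar N$. The automorphism $\sigma$ of $R|_O$ integrates to a local affine map of $\bar N$, which preserves the parallel induced metric. Lemma 1 completes the proof. ∎

## 4. Splitting into factors

In Sections 4–6, $N$ is Riemannian and $M$ is complete and simply connected. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the transvection algebra of $N$, with involution $\theta$. Thus $\mathfrak p=T_oN$, the algebra $\mathfrak k\subset\mathfrak{so}(\mathfrak p)$ is spanned by the curvature operators, and $[u,v]=-R(u,v)$.

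The Killing form $B$ is negative definite on $\mathfrak k$. Since $B([u,v],[u,v])=B(u,[v,[u,v]])$, we have, for $u,v\in\mathfrak p$,
$$R(u,v)v=0\ \Longrightarrow\ [u,v]=0.\tag{6}$$

Call $f$ *simple* if $N$ is simply connected, $O$ generates $\mathfrak g$, $\alpha\ne0$, and $O$ is a simple real module.

**Proposition 7.** *There is a decomposition $f=\iota\circ(\mathrm{id}\times f_1\times\dots\times f_r)$, with $\iota$ totally geodesic, in which every $f_i$ is simple.*

*Proof.* The algebra $\mathcal A$ is closed under adjoints. The common kernel of the $H_x$ on $O$ is $O_0=W_0:=\ker\alpha$. So there is an orthogonal decomposition
$$O=O_0\oplus O_1\oplus\dots\oplus O_r,$$
where each $O_i=W_i\oplus Z_i$, $i\ge1$, is a simple module on which $H$ acts nontrivially.

For $i\ne j$ we have $\alpha(W_i,W_j)\subset O_i\cap O_j=0$. So for $x\in W_i$, the operator $H_x$ kills $W_j$. Being skew and odd on $O_j$, it kills all of $O_j$. In particular $Z_i=\operatorname{span}\alpha(W_i,W_i)$, and $O_1,\dots,O_r$ are pairwise non-isomorphic. They are therefore the only simple submodules on which $H$ acts nontrivially.

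The holonomy group of $D$ is connected and preserves the tensors $H$ and $\sigma$. It thus preserves each $O_i$. De Rham's theorem gives $M=M_0\times\dots\times M_r$, with $M_i$ tangent to $W_i$.

Let $i\neq j$, $x\in W_i$ and $y\in W_j$. Then $R^M(x,y)=0$ and $[H_x,H_y]=0$, so $R(x,y)|_O=0$ by (1) and (2). The operators $H_z$ generate $O_i\wedge O_j$ from $W_i\wedge W_j$. Lemma 2 gives $R(O_i,O_j)O=0$, and (6) gives $[O_i,O_j]=0$.

Hence the Lie triple systems $\mathfrak p_i$ generated by the $O_i$ commute with each other. They are also mutually orthogonal. Indeed, $\mathfrak p_i=O_i+[[\mathfrak p_i,\mathfrak p_i],\mathfrak p_i]$, and the second summand is orthogonal to $\mathfrak p_j$ because $[\mathfrak p_i,\mathfrak p_i]$ consists of skew maps that kill $\mathfrak p_j$.

So $\bigoplus\mathfrak p_i$ is a Lie triple system. The corresponding complete totally geodesic submanifold has universal cover $N_0\times\dots\times N_r$. By Lemma 1, $f$ maps into this submanifold, and it lifts to the cover.

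For $x=\sum x_i$ with $x_i\in W_i$, formula (3) gives $c_x=\sum c_{x_i}$, with $c_{x_i}$ in $\mathfrak p_i$. So the lift is a product $f_0\times\dots\times f_r$, and $f_1,\dots,f_r$ are simple. Finally $f_0$ is totally geodesic, so $\mathfrak p_0=W_0$ and $f_0$ is an isometry. ∎

**Lemma 8.** *A simple immersion without exceptional lines is of type* (S).

*Proof.* We have $\dim M\geq2$, since otherwise $W_{\mathbb C}$ is itself exceptional. By Proposition 4, $O=\mathfrak p$, and $\sigma$ integrates to an isometry of $N$. The same holds at every point, so $f$ is symmetric by Lemma 1.

The skew derivations $H_x$ preserve each de Rham factor of $\mathfrak p$, and $\sigma$ permutes these factors. By simplicity, $N$ is Euclidean, or irreducible, or $\mathfrak p=P\oplus\sigma P$ with $P$ an irreducible factor.

In the last case let $I$ be $1$ on $P$ and $-1$ on $\sigma P$. Then $I$ is self-adjoint, commutes with the $H_x$, and maps $W$ onto $Z$. The form $\langle H_xy,Iz\rangle$ on $W^3$ is symmetric in $x,y$ and skew in $y,z$, so it is zero. This gives $\alpha=0$, a contradiction. ∎

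**Lemma 9.** *A simple immersion with an exceptional line is a circle or a surface. In the second case there are a number $\mu>0$, a basis $e,\bar e$ of $W_{\mathbb C}$ and a basis $\nu,\bar\nu$ of $Z_{\mathbb C}$ such that $\langle e,e\rangle=0$, $\langle e,\bar e\rangle=1$, and*
$$H_ee=\nu,\qquad H_e\bar e=0,\qquad H_e\nu=0,\qquad H_e\bar\nu=-\mu\bar e.\tag{7}$$

*Proof.* Let $\mathbb Ce$ be exceptional. The map $\xi\mapsto A_\xi$ is injective on $Z_{\mathbb C}$, and $\ker\alpha=0$. By (5), $\alpha(W_{\mathbb C},e)$ is a line $\mathbb C\nu$, and $A_\nu$ is a nonzero multiple of $\langle e,\cdot\rangle e$.

The space $V=\mathbb Ce\oplus\mathbb C\nu$ is a submodule, so $O_{\mathbb C}=V+\bar V$ by simplicity. Hence $\dim W\le2$. If $\dim W=1$, then $f$ is a circle.

If $\dim W=2$, then $e,\bar e$ are independent. So are $A_\nu,A_{\bar\nu}$, and hence $\nu,\bar\nu$. Thus $\alpha(e,\bar e)\in V\cap\bar V=0$. Normalize so that $\langle e,\bar e\rangle=1$ and $\nu=\alpha(e,e)$. From $\langle A_\nu e,\bar e\rangle=0$ we get $\langle e,e\rangle=0$, and so $A_\nu e=0$. Finally $A_{\bar\nu}e=\mu\bar e$ with $\mu=\langle\nu,\bar\nu\rangle>0$. ∎

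## 5. The surfaces (G) and (F)

**The sphere (G).** Here $[h_1,E_2]=-3E_2$ and $[h_2,E_1]=-E_1$. Put $X=\sqrt6E_1+\sqrt{10}E_2$. Then
$$[X,-\bar X]=6h_1+10h_2=:h,\qquad [h,X]=2X.$$
So $X,\bar X,h$ span the complexification of a subalgebra $\mathfrak s\cong\mathfrak{su}(2)$. It has the form required in Lemma 3, with $W_{\mathbb C}=\operatorname{span}(E_1,F_1)$ and $\psi(\sqrt6E_1)=\sqrt{10}E_2$.

Let $\beta_1,\beta_2$ be the simple roots. Then $Z_{\mathbb C}$ is the sum of the root spaces of $\pm(\beta_1+\beta_2)$, which is orthogonal to $W$. Since $\beta_1+2\beta_2$ is not a root, $[\psi(W),Z]\subset W$. So the orbit is parallel.

For $\nu=[E_2,E_1]$, the vector $R(\nu,E_1)\nu=-[[\nu,E_1],\nu]$ is a nonzero root vector of $3\beta_1+2\beta_2$. Hence (4) fails.

**The surfaces (F).** Let $g_{FS}$ have holomorphic sectional curvature $4$, and let $J$ be the complex structure. The three exponentials defining $\varphi$, divided by $\sqrt3$, give a horizontal isometric lift $\tilde\varphi:\mathbb C\to S^5$. So $\varphi$ is isometric and Lagrangian. Differentiating twice gives
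$$d^2\tilde\varphi(u,v)=-\langle u,v\rangle\tilde\varphi+\tfrac{i}{\sqrt2}\,d\tilde\varphi(\bar u\bar v),$$
so $\alpha(u,v)=\frac1{\sqrt2}J\varphi_*(\bar u\bar v)$. The fields $e=\sqrt2\,\varphi_*\partial_w$ and $\nu=J\bar e$ therefore satisfy
$$\nabla_ee=\nu,\qquad\nabla_{\bar e}e=0,\qquad\nabla_e\nu=0,\qquad\nabla_{\bar e}\nu=-e.\tag{8}$$
Thus $\varphi$ is parallel and satisfies (7) with $\mu=1$. It is symmetric, because it is homogeneous and complex conjugation is the symmetry at $w=0$. The curvature formula of $\mathbb CP^2$ gives $R(\nu,e)\nu=-3\bar e$.

For $\Phi$, let $e_j,\nu_j$ be these fields in the $j$-th factor, evaluated at $\lambda_jw$. The tangent field $e=(\lambda_je_j)_j$ and the normal field $\nu=(\lambda_j^2\nu_j)_j$ again satisfy (8), because $|\lambda_j|=1$. So $\Phi$ is parallel. Moreover,
$$R(\nu,e)\nu=-3(\lambda_j^5\bar e_j)_j,\qquad \bar e=(\lambda_j^{-1}\bar e_j)_j .$$
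The first vector is tangent only if all $\lambda_j^6$ are equal. Hence (4) fails.

## 6. There are no other exceptions

**Proposition 10.** *Let $f$ be a parallel surface satisfying (7), where $N$ is simply connected and $O$ generates $\mathfrak g$. Then $f$ is of type* (S), (G) *or* (F).

*Proof.* Since $O$ generates $\mathfrak g$, an element of $\mathfrak k_{\mathbb C}$ that kills $O$ is zero. We use this repeatedly.

**Step 1: the curvature.** Let $\kappa$ be the Gauss curvature of $M$, which is constant, and put $c=\kappa+\mu$. The operator $R^D(e,\bar e)$ has eigenvalues $\kappa,2\kappa$ on $e,\nu$. The operator $[H_e,H_{\bar e}]$ has eigenvalues $\mu,-\mu$ on these vectors. By (1),
$$R(e,\bar e)e=ce,\qquad R(e,\bar e)\nu=(2\kappa-\mu)\nu,\tag{9}$$
with the opposite eigenvalues on $\bar e,\bar\nu$.

If $c=0$, then (6) gives $R(e,\bar e)=0$. Then $\kappa=-\mu$ and $2\kappa=\mu$, which is impossible since $\mu>0$. So $c\ne0$.

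Lemma 2, applied to $H_e(e\wedge\bar e)=\nu\wedge\bar e$, gives
$$R(\nu,\bar e)|_O=[H_e,R(e,\bar e)]|_O=(2\mu-\kappa)H_e.\tag{10}$$
Put $a=2(2\mu-\kappa)/c$.

**Step 2: Chevalley generators.** The elements
$$E_1=e,\qquad F_1=-\tfrac2c\,\bar e,\qquad h_1=[E_1,F_1]=\tfrac2cR(e,\bar e)$$
form an $\mathfrak{sl}_2$-triple, and $[h_1,\nu]=(2-a)\nu$.

If $a=0$, then (10) gives $[F_1,\nu]=0$. So $\nu$ is a lowest weight vector of weight $2$ in a finite-dimensional representation, which is impossible. Hence $a\neq0$, and we may define
$$E_2=\frac{R(\nu,\bar e)}{2\mu-\kappa},\qquad F_2=-\frac{\bar E_2}{\mu},\qquad h_2=[E_2,F_2].$$
These elements lie in $\mathfrak k_{\mathbb C}$ and preserve $O_{\mathbb C}$. There $E_2$ acts as $H_e$, and $F_2$ acts as $-H_{\bar e}/\mu$. The element $h_2$ has eigenvalues $-1,1,1,-1$ on $e,\nu,\bar e,\bar\nu$.

Reading off the actions on $O_{\mathbb C}$, we obtain
$$[h_1,h_2]=0,\quad [E_i,F_j]=\delta_{ij}h_i,\quad [h_i,E_j]=a_{ij}E_j,\quad [h_i,F_j]=-a_{ij}F_j,\tag{11}$$
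where
$$(a_{ij})=\begin{pmatrix}2&-a\\-1&2\end{pmatrix}.$$
So $E_2$ is a lowest weight vector of weight $-a$ for the first triple, and $a$ is a positive integer. The representation theory of $\mathfrak{sl}_2$ also gives the Serre relations
$$(\operatorname{ad}E_i)^{1-a_{ij}}E_j=(\operatorname{ad}F_i)^{1-a_{ij}}F_j=0\qquad(i\ne j).\tag{12}$$
The $E_i,F_i$ generate $\mathfrak g_{\mathbb C}$, because $\nu=[E_2,E_1]$. The involution $\theta$ is $-1$ on $E_1,F_1$ and $+1$ on $E_2,F_2$.

The definitions of $a$ and $c$ give
$$\mu=\frac{a+2}{6}\,c,\qquad\kappa=\frac{4-a}{6}\,c .$$
In particular $c>0$. Invariance of $B$ gives
$$B(h_1,h_2)=-\tfrac a2B(h_2,h_2)=-\tfrac12B(h_1,h_1),$$
and therefore
$$B(h_1+2h_2,h_1+2h_2)=(4-a)B(h_2,h_2).$$
Both $h_i$ lie in $i\mathfrak k$, where $B$ is positive definite. Hence $a\in\{1,2,3,4\}$, and $h_1+2h_2=0$ if $a=4$.

**Step 3: the cases $a\le3$.** By Serre's theorem, $\mathfrak g_{\mathbb C}$ is simple of type $A_2$, $B_2$ or $G_2$. The space $\mathfrak p_{\mathbb C}$ is the sum of the root spaces for which the coefficient of the first simple root is odd.

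If $a=1$ or $a=2$, then $\dim\mathfrak p=4$, so $\mathfrak p=O$. The automorphism $E_i\mapsto-E_i$, $F_i\mapsto-F_i$ restricts to $\sigma$ on $\mathfrak p$. By Lemma 1, $f$ is of type (S). These two surfaces are the conic in $\mathbb CP^2$ and the Veronese surface in $S^4$.

If $a=3$, put
$$E_1'=\sqrt{2/c}\,E_1,\qquad E_2'=E_2/\sqrt\mu,\qquad F_i'=-\overline{E_i'}.$$
These are again Chevalley generators. So $(\mathfrak g,\theta)$ is the pair used in (G), and $N=G_2/SO(4)$. Since $\mu=5c/6$,
$$e+E_2=\sqrt{c/12}\,\big(\sqrt6E_1'+\sqrt{10}E_2'\big).$$
Also $\alpha(e,\cdot)=[E_2,\cdot]$ on $W_{\mathbb C}$. By Lemma 3, $f$ and (G) have the same 2-jet. Their domains then have the same constant curvature, and Lemma 1 shows that the immersions are congruent.

**Step 4: the case $a=4$.** Now $\kappa=0$. Rescale the metric so that $c=\mu=1$.

We first show that $\mathfrak g$ is compact and semisimple. Let $e'$ be the component of $e$ in a de Rham factor of nonpositive curvature. By (9),
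$$\langle e',\bar e'\rangle=\langle R(e',\bar e')e',\bar e'\rangle\le0,$$
so $e'=0$. The component of $\nu=[E_2,e]$ then vanishes too. Since $O$ generates $\mathfrak g$, there is no such factor.

Let $\mathfrak l$ be the Lie algebra presented by (11), (12) with $a=4$, and $h_1+2h_2=0$. By the Gabber–Kac theorem and the realization of the affine algebra $A_2^{(2)}$ [Kac, Thms. 9.11 and 8.3],
$$\mathfrak l\cong\{X\in\mathfrak{sl}_3(\mathbb C[t,t^{-1}]):X(-t)=-X(t)^{T}\}.$$
Under this isomorphism $E_1,F_1,E_2,F_2$ have degrees $0,0,1,-1$ in $t$.

We recall the standard description of the finite-dimensional simple quotients $\mathfrak l/\mathfrak i$. Since
$$[t^2\mathfrak i,\mathfrak l]=[\mathfrak i,t^2\mathfrak l]\subset\mathfrak i$$
and the quotient has no centre, we have $t^2\mathfrak i\subset\mathfrak i$. By Schur's lemma, $t^2$ acts on the quotient as a scalar $z^2$. This scalar is nonzero because $t^2\mathfrak l=\mathfrak l$. Evaluation at $z$ identifies $\mathfrak l/(t^2-z^2)\mathfrak l$ with $\mathfrak{sl}_3(\mathbb C)$, so $\mathfrak i=(t^2-z^2)\mathfrak l$.

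Steps 1 and 2 apply to the Clifford torus $\varphi$, with $a=4$. They give generators $E_i^\circ,F_i^\circ,h_i^\circ$ of $\mathfrak{su}(3)_{\mathbb C}$, and hence one such quotient. Rescaling $t$, we see that every finite-dimensional simple quotient map is, up to isomorphism of the target, of the form
$$\varepsilon_z:(E_1,F_1,E_2,F_2)\mapsto(E_1^\circ,F_1^\circ,zE_2^\circ,z^{-1}F_2^\circ),\qquad z\in\mathbb C^*.$$
Moreover, $\ker\varepsilon_z=\ker\varepsilon_{z'}$ if and only if $z^2=z'^2$.

Therefore $\mathfrak g_{\mathbb C}=\mathfrak{sl}_3(\mathbb C)^k$, with generators given by $(\varepsilon_{z_1},\dots,\varepsilon_{z_k})$, where the $z_j^2$ are distinct.

Since $\mathfrak g$ is compact, its conjugation preserves each summand. Let $C_j$ be its restriction to the $j$-th summand, and let $C$ be the conjugation of $\mathfrak{su}(3)$. We have $\bar E_1=-F_1/2$ and $\bar E_2=-F_2$, and the same formulas hold for the generators of $\varphi$. Checking on generators gives
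$$CC_j\circ\varepsilon_{z_j}=\varepsilon_{1/\bar z_j}.$$
Comparing kernels gives $|z_j|=1$, and then $C_j=C$. On generators, $\theta$ also agrees with the product of the involutions of $\mathbb CP^2$.

So $N=(\mathbb CP^2)^k$ with a metric $\sum r_j^2g_{FS}$. If $e^\circ,\nu^\circ$ are the vectors (7) for $\varphi$, then
$$e=(e^\circ,\dots,e^\circ),\qquad\nu=(z_1\nu^\circ,\dots,z_k\nu^\circ).$$
For real $s$, the isotropy element $\exp(ish_1^\circ)$ multiplies $e^\circ$ by $\exp(2is)$ and $\nu^\circ$ by $\exp(-2is)$. Choose $\lambda_j$ with $\lambda_j^3=z_j$. After an isometry of each factor,
$$e=(\lambda_je^\circ)_j,\qquad\nu=(\lambda_j^2\nu^\circ)_j .$$
This is the 2-jet of $\Phi$, and the $\lambda_j^6$ are distinct. By Lemma 1, $f$ is of type (F) if $k\ge2$. If $k=1$, it is the Clifford torus, which is of type (S). ∎

*Proof of Theorem A and the Corollary.* Proposition 7 reduces the classification to simple immersions. Lemmas 8 and 9 and Proposition 10 show that these are of the four stated types. Products of parallel immersions are parallel, and so are their compositions with totally geodesic immersions. The assertions about (G) and (F) were proved in Section 5.

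The Corollary follows because products of symmetric immersions are symmetric, the domains of (C) and (F) are flat, the domain of (G) is a 2-sphere, and the targets of (G) and (F) are of compact type. ∎

## 7. An indefinite counterexample

By the Corollary, every parallel immersion of a round $S^n$, $n\ge3$, into a Riemannian symmetric space is symmetric in a totally geodesic submanifold. This fails in indefinite signature. Since $S^n$ satisfies hypothesis (b) of Theorem B, hypothesis (a) cannot be dropped.

**Proposition 11.** *For every $n\ge3$ there is a parallel isometric immersion of a round $S^n$ into some $SL(m,\mathbb R)$, with a bi-invariant metric, that is not symmetric in any totally geodesic submanifold.*

*Proof.* Let $V=\mathbb Rv_0\oplus\mathbb R^n$ be Euclidean, with $v_0$ a unit vector. Make
$$\mathfrak n=S^5V\oplus S^5(\Lambda^2V)$$
a Lie algebra by declaring the second summand central and polarizing $[u^5,v^5]=(u\wedge v)^5$. If $P$ is divisible by $v_0^i$, $P'$ is divisible by $v_0^j$, and $i+j>5$, then $[P,P']=0$, because every term contains $v_0\wedge v_0$.

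Put $\mathfrak g=\mathfrak{so}(V)\ltimes\mathfrak n$. Let $s$ be $1$ on $v_0$ and $-1$ on $\mathbb R^n$. Define an involution $\theta$ to be the natural action of $s$ on $\mathfrak{so}(V)$ and on $S^5(\Lambda^2V)$, and minus that action on $S^5V$. Let $G$ be the simply connected group of $\mathfrak g$, and let $G/K$ be the associated symmetric space.

By Ado's theorem, $\mathfrak g$ has a faithful representation in which $\mathfrak n$ acts nilpotently. Its image lies in $\mathfrak{sl}(m,\mathbb R)$. The form $-\operatorname{tr}(XY)$ vanishes on $\mathfrak n\times\mathfrak g$ and is positive definite on $\mathfrak{so}(V)$. Give $SL(m,\mathbb R)$ the corresponding bi-invariant metric. The Cartan map $gK\mapsto g\theta(g)^{-1}$ induces a totally geodesic immersion $G/K\to SL(m,\mathbb R)$. The induced metric is invariant, with radical $\mathfrak p\cap\mathfrak n$.

Identify $W=\mathfrak p\cap\mathfrak{so}(V)$ with $\mathbb R^n$, so that $x\cdot v_0=x$ and $x\cdot y=-\langle x,y\rangle v_0$. Put $\eta=v_0^5$. Each $X\cdot\eta$ with $X\in\mathfrak{so}(V)$ is divisible by $v_0^4$, so
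$$\mathfrak s=\{X+X\cdot\eta:X\in\mathfrak{so}(V)\}$$
is a subalgebra, and $\mathfrak s\cap\mathfrak k=\mathfrak{so}(n)$. Its orbit is an immersed round sphere. In the notation of Lemma 3,
$$\psi(x)=5v_0^4x,\qquad[\psi(x),y]=-20v_0^3xy+5\langle x,y\rangle v_0^5 .$$
So $Z\subset\mathfrak n$ is orthogonal to $W$, and $[\psi(W),Z]=0$. The orbit is therefore parallel.

For a unit vector $x\in\mathbb R^n$ and $\xi=\alpha(x,x)$,
$$R(\xi,x)\xi=[x\cdot\xi,\xi]=1200\,[v_0^2x^3,v_0^3x^2]=-120\,(v_0\wedge x)^5\notin W .$$
Hence (4) fails. ∎
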